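\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}} \newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}} \newcommand{\PP}{\mathbb{P}}
\newcommand{\la}{\langle} \newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim} \newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon} \newcommand{\p}{\partial}
\newcommand{\ii}{\mathrm{i}} \newcommand{\Id}{\mathrm{Id}}
\newcommand{\cN}{\mathcal{N}} \newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}} \newcommand{\cT}{\mathcal{T}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Div}{div} \DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Incompressible elastodynamics]{Incompressible elastodynamics:
Small initial data in $H^3(\R^2)$ and $H^3(\R^3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

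\begin{abstract}
Global existence and scattering are proved for incompressible
neo-Hookean elastodynamics in two and three dimensions, for data which
are small in $H^3$. No weight, symmetry or angular regularity is assumed.
The global bounds also hold for the viscoelastic system, uniformly in the
viscosity $\nu\in[0,1]$. The missing $L^2L^\infty$ Strichartz estimate is
replaced by estimates in null frames, and an algebraic identity carries
the null structure across the pressure.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sect:intro}

This paper is about the stability of an incompressible elastic medium
under perturbations which are small and regular, but not localized in
space.

Waves with such data have no rate of decay, so one has to work with
space-time norms. A cubic interaction calls for the norm
$L^2_tL^\infty_x$, which is not available in the physical dimensions. On
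a time interval of length $T$, a free wave in $\R^n$ of unit frequency and
unit energy can have this norm as large as $(\log T)^{1/2}$ if $n=3$, and
$T^{1/4}$ if $n=2$. The same failure limits the unweighted results for
quasilinear wave equations in \cite{St,GLY}. For gravity water waves, a
logarithmic obstruction of this kind was recently overcome in \cite{IPT}.

Bejenaru and Herr \cite{BH} faced a missing $L^2_tL^\infty_x$ estimate for
the cubic Dirac equation. Developing an idea of Tataru \cite{Ta}, they
split a wave into pieces, each of which is in $L^2L^\infty$ in its own
coordinate frame, and paired these with energy estimates in the same
frames. The energy estimates degenerate at small angles, and a null
structure makes up for the loss. We apply this scheme to the quasilinear
and nonlocal system
\begin{equation}\label{eq:el}
\begin{cases}
\p_tv+v\cdot\nabla v+\nabla p=\Div(FF^T)+\nu\Delta v,\\
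\p_tF+v\cdot\nabla F=(\nabla v)F,\qquad \Div v=0,
\end{cases}
\end{equation}
in $\R^n$. Here $v$ is the velocity, $F$ the deformation gradient and $p$
the pressure. For $\nu=0$ this is incompressible neo-Hookean (or Hookean)
elastodynamics. For $\nu>0$ it is the Oldroyd model of a viscoelastic
fluid at infinite Weissenberg number. Data $(v_0,F_0)$ are called
\emph{admissible} if $\Div v_0=0$ and $F_0$ comes from a deformation, that
is, $F_0=(\nabla X_0)\circ X_0^{-1}$ for a diffeomorphism $X_0$ of $\R^n$
with $\det\nabla X_0=1$. The motion $X$ and the displacement $u$ are
defined by
\[
\p_tX=v(t,X),\qquad X(0)=X_0,\qquad u(t,x)=X(t,x)-x.
\]

For $\nu=0$ and $n=3$, small global solutions go back to Ebin \cite{Eb}
and to Sideris and Thomases \cite{ST1,ST2}. For $n=2$, Lei, Sideris and
Zhou \cite{LSZ} proved almost global existence and Lei \cite{Lei} proved
global existence. Wang \cite{Wa} gave a second proof, and the top order
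energy was shown to stay bounded in \cite{LW,Cai}. All of these results
assume smallness in weighted norms, such as those generated by the scaling
and rotation fields. For $\nu>0$ no weights are needed
\cite{LLZ,CZ,LeLZ}, but the allowed size of the data depends on $\nu$.
Thresholds independent of $\nu$ were obtained by Kessenich \cite{Ke} for
$n=3$ and by Cai, Lei, Lin and Masmoudi \cite{CLLM} for $n=2$, again in
weighted spaces. For $\nu=0$ and unweighted data, the results known to us
are local in time, see \cite{AK}.

We remove the weights altogether.

\begin{thm}\label{thm:main}
Let $n\in\{2,3\}$. There are $\eps_0,C>0$ such that the following holds
for all $\nu\in[0,1]$ and all admissible data with
\[
\eps:=\|(v_0,F_0-\Id)\|_{H^3(\R^n)}\le\eps_0 .
\]

{\rm i)} The system \eqref{eq:el} has a unique global solution with
$(v,F-\Id)\in C([0,\infty);H^3)$, and
\begin{equation}\label{eq:main}
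\|(v,F-\Id)\|_{L^\infty_tH^3}+\sqrt\nu\,\|\nabla v\|_{L^2_tH^3}\le C\eps .
\end{equation}

{\rm ii)} If $\nu=0$, the solution exists for all $t\in\R$ and scatters.
More precisely, there are divergence free solutions $u_\pm$ of the free
wave equation such that
\[
\lim_{t\to\pm\infty}\|\nabla_{t,x}(u-u_\pm)(t)\|_{H^3}=0 .
\]
\end{thm}

For instance, one may take $F_0=\Id$ and any small divergence free
$v_0\in H^3$, such as a sum of infinitely many bumps at arbitrarily large
distances from each other. The exponent $3$ is the first integer above the
classical threshold $\frac n2+1$; we do not claim that it is optimal. By
the usual $L^2$ estimate for differences, \eqref{eq:main} also yields the
inviscid limit in $C([0,T];H^s)$ for all $T<\infty$ and $s<3$.

Let us outline the argument. We work in Lagrangian coordinates, where the
linear part is the flat wave operator. The null structure in these
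coordinates was exploited by Lei \cite{Lei}. Our frames are given by the
null planes $t+\om\cdot x=\mathrm{const}$. For free waves, pairing plane
waves with the energy flux through these planes is a known proof of the
null form estimates of \cite{KM}, see \cite{Ta,KRT}.

In contrast to \cite{BH}, the two halves of the scheme are propagated by
different methods. The energy in frames is controlled up to top order by
Alinhac's ghost weight \cite{Al}, with plane phases in place of $t-|x|$.
That the ghost weight is compatible with the pressure was observed in
\cite{LSZ}. The $L^2L^\infty$ structure is controlled, with a loss of
derivatives, by a Duhamel formula in the frames, in the spirit of
\cite[Theorem 2.3]{BH}. Here the Leray projection supplies the angular
gain which the spinorial projections supply for the Dirac equation.

The main new difficulty is a term in which the pressure multiplies a null
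form of two top order factors. Neither factor has an $L^2L^\infty$
structure. The pressure gradient, however, is dominated by an average of
null forms of low order factors. Lemma \ref{lem:swap} exchanges partners
between the two null forms, although they are evaluated at different
points. It is an analogue for covectors of the Fierz rearrangements for
spinors.

Finally, at frequency $\lambda$ the viscosity is a perturbation on time
intervals of length $(\nu\lambda^2)^{-1}$. Our spaces are designed so that
the dissipation allows us to sum over these intervals.

Section \ref{sect:le} contains the estimates in frames. In Section
\ref{sect:red} we pass to Lagrangian coordinates and describe the null
structure. The function spaces are introduced in Section \ref{sect:fs},
and the multilinear estimates are proved in Section \ref{sect:bil}. In
Section \ref{sect:nl} we close the a priori bound and prove Theorem
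\ref{thm:main}.

\subsection{Notation}
From now on $n\in\{2,3\}$. Implicit constants depend only on $n$. Greek
indices $\alpha,\beta,\dots$ run from $0$ to $n$, Latin indices from $1$
to $n$, and repeated indices are summed. We write $\p_0=\p_t$,
$\Box=\p_t^2-\Delta$ and $d\phi=(\p_t\phi,\nabla\phi)$. The derivatives
$\p^a,\p^b,\p^\gamma$ are spatial. The symbol $L^q$ without a subscript
refers to space-time. Norms of vector valued functions are summed over the
components; in particular, $du$ stands for the family $du^1,\dots,du^n$.

Let $\be_0,\dots,\be_n$ be the standard basis of $\C^{1+n}$. For
$V,W\in\C^{1+n}$ we set $V\cdot W=V_\alpha W_\alpha$ and
\begin{gather*}
\la V,W\ra=m^{\alpha\beta}V_\alpha W_\beta=V_0W_0-V_jW_j,\qquad
(V\wedge W)_{\alpha\beta}=V_\alpha W_\beta-V_\beta W_\alpha,\\
\cN(V,W)=|\la V,W\ra|+|V\wedge W| .
\end{gather*}
For functions we write
$Q_{\alpha\beta}(\phi,\phi')=(d\phi\wedge d\phi')_{\alpha\beta}$.

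For $\om\in\Sp^{n-1}$ let
\[
t_\om=t+\om\cdot x,\qquad \ell_\om=dt_\om=(1,\om),\qquad
V^\om=V-V_0\ell_\om .
\]
Since $\cN(\ell_\om,\ell_\om)=0$, we have
\begin{equation}\label{eq:null}
\cN(\ell_\om,V)\ls|V^\om| .
\end{equation}
Let $x'$ be the component of $x$ orthogonal to $\om$, and let
$x_\om=(t,x')$. The linear change of variables
$(t,x)\mapsto(t_\om,x_\om)$ preserves Lebesgue measure.

The letters $\lambda,\mu,\theta$ denote numbers in $2^{\mathbb Z}$. Let
$\chi_\lambda$ be a standard radial dyadic partition of unity, supported
in $\lambda/2\le|\xi|\le2\lambda$, and let
$\tilde\chi_\lambda=\chi_{\lambda/2}+\chi_\lambda+\chi_{2\lambda}$. The
corresponding spatial Fourier multipliers are $P_\lambda$ and
$\tilde P_\lambda$. We put
\[
c_\lambda=\lambda^{\frac12}+\lambda^{\frac32},\qquad\text{so that}\qquad
\lambda^{\frac{n-1}2}+\lambda^{\frac n2}\ls c_\lambda .
\]
We write $\eta=\xi/|\xi|$, and $L=(L_0,\dots,L_n)$ is the multiplier with
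symbol $\ell_\eta=(1,\eta)$. Finally, $\PP$ is the Leray projection and
$\PP^\perp=1-\PP$.

\section{Linear estimates}\label{sect:le}

The space-time gradient of a real free wave of finite energy is the real
part of $Le^{\ii t|\nabla|}\phi$ for some $\phi\in L^2_x$. We therefore
study this propagator.

\subsection{An $L^2L^\infty$ type estimate}
The following decomposition goes back to \cite{Ta}. It matters for us that
the piece in the frame $\om$ is a scalar multiple of $\ell_\om$.

\begin{thm}\label{thm:pw}
If $\phi\in L^2_x$ and $\hat\phi$ is supported in $|\xi|\le4\lambda$, then
\[
Le^{\ii t|\nabla|}\phi=\int_{\Sp^{n-1}}\varphi_\om(t_\om)\,\ell_\om\,d\om,
\qquad
\int_{\Sp^{n-1}}\|\varphi_\om\|_{L^2\cap L^\infty(\R)}\,d\om
\ls c_\lambda\|\phi\|_{L^2_x}.
\]
\end{thm}

\begin{proof}
Polar coordinates give the formula, with
\[
\varphi_\om(\tau)=(2\pi)^{-n}\int_0^\infty
e^{\ii\tau r}\hat\phi(r\om)r^{n-1}\,dr .
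\]
By Plancherel in $r$ and Cauchy-Schwarz in $\om$, we have
$\int\|\varphi_\om\|_{L^2(\R)}d\om\ls\lambda^{\frac{n-1}2}\|\phi\|_{L^2_x}$.
Bernstein's inequality gives
$\|\varphi_\om\|_{L^\infty(\R)}\ls\lambda^{\frac12}\|\varphi_\om\|_{L^2(\R)}$.
\end{proof}

\subsection{Energy estimates in the null frames}

\begin{thm}\label{thm:energy}
Let $\om\in\Sp^{n-1}$.

{\rm i)} For all $\phi\in L^2_x$,
\begin{equation}\label{eq:flux}
\|(Le^{\ii t|\nabla|}\phi)^\om\|_{L^\infty_{t_\om}L^2_{x_\om}}
\ls\|\phi\|_{L^2_x}.
\end{equation}

{\rm ii)} Let $\be\in\Sp^{n-1}$ and let $M$ be the multiplier with symbol
$M(\xi)=\be\cdot(\eta-\om)\tilde\chi_\lambda(\xi)$. Suppose that $g$
vanishes outside a bounded time interval and that
$\|g\|_{L^1_{t_\om}L^2_{x_\om}}\le1$, $\|g\|_{L^2}\le1$. Then
\begin{equation}\label{eq:duh}
L\int_{-\infty}^te^{\ii(t-s)|\nabla|}Mg(s)\,ds
=\int_\R1_{\{t_\om>\tau\}}Le^{\ii t|\nabla|}\phi_\tau\,d\tau
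+\varphi\,\ell_\om+Y,
\end{equation}
where $\hat\phi_\tau$ is supported in $|\xi|\le4\lambda$,
$\int\|\phi_\tau\|_{L^2_x}d\tau\ls1$, and
\begin{equation}\label{eq:rem}
\|\varphi\|_{L^2_{t_\om}L^\infty_{x_\om}}+\|\varphi\|_{L^\infty}
+\|Y\|_{L^2_tL^\infty_x}\ls\lambda^{\frac{n-1}2}.
\end{equation}
\end{thm}

\begin{proof}
After a rotation we may assume $\om=(1,0,\dots,0)$, so that $x=(x_1,x')$
and $t_\om=t+x_1$.

i) Let $\sigma=|\xi|-\xi_1$. The map $\xi\mapsto(\sigma,\xi')$ is
injective on $\{\xi'\ne0\}$, and the modulus of its Jacobian is
\begin{equation}\label{eq:jac}
1-\eta_1=\tfrac12|\eta-\om|^2 .
\end{equation}
On the plane $t_\om=\tau$ we have
\[
(Le^{\ii t|\nabla|}\phi)^\om=(2\pi)^{-n}\int
e^{\ii(t\sigma+x'\cdot\xi')}e^{\ii\tau\xi_1}(0,\eta-\om)\hat\phi(\xi)\,d\xi .
\]
Now \eqref{eq:flux} follows from Plancherel's theorem in $(t,x')$ and
\eqref{eq:jac}.

ii) The left hand side of \eqref{eq:duh} is the space-time convolution
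$(1_{\{t>0\}}K)*g$, where
\[
K(t,x)=(2\pi)^{-n}\int e^{\ii(t|\xi|+x\cdot\xi)}\ell_\eta M(\xi)\,d\xi .
\]
By part i) we have $K\in L^\infty_{t_\om}L^2_{x_\om}$, so the convolution
converges absolutely. We split
\[
1_{\{t>0\}}K=1_{\{t_\om>0\}}K+R .
\]
Let $g_\tau(s,x')=g(s,\tau-s,x')$ be the restriction of $g$ to
$t_\om=\tau$. If we integrate over these planes first, then
$(1_{\{t_\om>0\}}K)*g$ becomes the integral on the right of
\eqref{eq:duh}, with
\[
\hat\phi_\tau(\xi)=M(\xi)e^{-\ii\tau\xi_1}\hat g_\tau(\sigma,\xi').
\]
By \eqref{eq:jac}, $\|\phi_\tau\|_{L^2_x}\ls\|g_\tau\|_{L^2_{x_\om}}$,
which gives the required bound.

It remains to prove \eqref{eq:rem} for $\varphi=R_0*g$ and $Y=R^\om*g$.
Write $R=\sum_{\theta\le4}R_\theta$ by inserting the factors
$\chi_\theta(\eta-\om)$ into the definition of $K$. On the support of the
resulting amplitude we have $|\xi|\approx\lambda$ and
$|\xi'|\ls\lambda\theta$. Since $\p_{\xi_1}\eta_1=|\xi'|^2|\xi|^{-3}$, it
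follows that for $j\ge0$
\begin{equation}\label{eq:symb}
|\p_{\xi_1}^j(1-\eta_1)|\ls_j\theta^2\lambda^{-j},\qquad
|\p_{\xi_1}^j(\eta-\om)|\ls_j\theta\lambda^{-j}.
\end{equation}
The cutoff $\chi_\theta(\eta-\om)$ is a smooth function of
$\theta^{-2}(1-\eta_1)$. Hence the amplitude of the component
$R_{\theta,0}$ has size $\theta$, that of $R_\theta^\om$ has size
$\theta^2$, and each $\xi_1$ derivative costs $\lambda^{-1}$.

We take the Fourier transform in $x'$. This leaves an integral in $\xi_1$
with phase $\Phi=t|\xi|+x_1\xi_1$, and
\[
\p_{\xi_1}\Phi=t_\om-t(1-\eta_1).
\]
On the support of $R$ we have $t\,t_\om\le0$, so there is no cancellation
and $|\p_{\xi_1}\Phi|\approx|t_\om|+\theta^2|t|$. By \eqref{eq:symb}, also
$|\p_{\xi_1}^{j+1}\Phi|\ls_j\lambda^{-j}|\p_{\xi_1}\Phi|$. Two
integrations by parts give
\[
|\mathcal F_{x'}R_{\theta,0}|+\theta^{-1}|\mathcal F_{x'}R_\theta^\om|
\ls\frac{\lambda\theta\,1_{\{|\xi'|\ls\lambda\theta\}}}
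{(1+\lambda|t_\om|+\lambda\theta^2|t|)^2}.
\]
By Plancherel in $x'$,
\[
\|R_{\theta,0}\|_{L^2}+\|R_\theta^\om\|_{L^1_tL^\infty_{x_1}L^2_{x'}}
\ls(\lambda\theta)^{\frac{n-1}2},
\]
which is summable in $\theta$. Young's inequality yields
\begin{gather*}
\|\varphi\|_{L^2_{t_\om}L^\infty_{x_\om}}
\le\|R_0\|_{L^2}\|g\|_{L^1_{t_\om}L^2_{x_\om}},\qquad
\|\varphi\|_{L^\infty}\le\|R_0\|_{L^2}\|g\|_{L^2},\\
\|Y\|_{L^2_tL^\infty_x}
\le\|R^\om\|_{L^1_tL^\infty_{x_1}L^2_{x'}}\|g\|_{L^2_tL^1_{x_1}L^2_{x'}} .
\end{gather*}
In the last norm we may replace $x_1$ by $t_\om$, and Minkowski's
inequality then bounds it by $\|g\|_{L^1_{t_\om}L^2_{x_\om}}$. This proves
\eqref{eq:rem}.
\end{proof}

\section{Reduction and null structure of elastodynamics}\label{sect:red}

We use the classical local theory in the following form. For admissible
data with $(v_0,F_0-\Id)\in H^3$ there is a unique maximal solution of
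\eqref{eq:el} with
\[
(v,F-\Id)\in C([0,T^*);H^3),\qquad
\sqrt\nu\,\nabla v\in L^2_{loc}([0,T^*);H^3),
\]
and $T^*=\infty$ if the $H^3$ norm stays bounded. This is the energy
method of \cite[Chapter 3]{MB}. It applies because $3>\frac n2+1$ and
because the top order terms cancel, $v$ and the columns of $F$ being
divergence free. See also \cite{ST1,LLZ}.

The matrices $\nabla X$ and $F\circ X$ solve the same linear ODE with the
same data. Hence $du=(v,F-\Id)\circ X$ and $\det\nabla X=1$. From now on
all functions, including $p$, are regarded as functions of the Lagrangian
variable $x$. Let $A=(\nabla X)^{-1}$. The Eulerian derivatives become
\[
D_i=A^j_i\p_j .
\]
They commute with each other, and they are skew-adjoint by the Piola
identity $\p_jA^j_i=0$. Differentiating $\det\nabla X=1$ gives
\begin{equation}\label{eq:constr}
D_i\p_\alpha u^i=0,\qquad \alpha=0,\dots,n.
\end{equation}
We only consider solutions for which $\|du(t)\|_{H^3}$ is small. Then
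$X(t)$ is uniformly bi-Lipschitz and
$\|A-\Id\|_{H^3}\ls\|\nabla u\|_{H^3}$. By the chain rule, the Eulerian and
Lagrangian $H^k$ norms are equivalent for $0\le k\le3$. This equivalence
holds as soon as $F-\Id$ is small in either of the two $H^3$ norms. We
will often use $H^2\subset L^\infty_x$.

The momentum equation now reads
\begin{equation}\label{eq:wave}
\Box u=-Z+\sqrt\nu\,\p_jG^j,\qquad Z_i=D_ip,\qquad
G^j=\sqrt\nu\,A^j_kA^l_k\p_l\p_tu .
\end{equation}
By the chain rule,
\begin{equation}\label{eq:f}
\nabla p=Z+f,\qquad f=Z_k\nabla u^k .
\end{equation}
Hence $\psi=\PP(\p_t+\ii|\nabla|)u$ satisfies
\begin{equation}\label{eq:half}
(\p_t-\ii|\nabla|)\psi=\PP f+\sqrt\nu\,\PP\p_jG^j,\qquad
\PP du=\re L\psi .
\end{equation}
Here $|\nabla|u$, and later $P_\lambda u$, are defined through
$\nabla u\in L^2_x$. The remaining part of $du$ is determined by the
constraint. Indeed, \eqref{eq:constr} says that
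$\p_j(A^j_i\p_\alpha u^i)=0$, so
\begin{equation}\label{eq:B}
\PP^\perp\p_\alpha u=\PP^\perp B_\alpha,\qquad
B^j_\alpha=(\Id-A)^j_i\,\p_\alpha u^i .
\end{equation}
If $n=2$, then $A=(1+\Div u)\Id-\nabla u$, and therefore
$B^j_\alpha=Q_{\alpha i}(u^i,u^j)$.

Next we take the divergence of the first equation in \eqref{eq:el} and use
\eqref{eq:constr}. This gives
\begin{equation}\label{eq:p}
-D_iD_ip=D_iD_jq^{ij}=\rho,
\end{equation}
where
\[
q^{ij}=\la du^i,du^j\ra,\qquad
\rho=A^k_iA^l_j\la d\p_ku^j,d\p_lu^i\ra .
\]
As usual, $p(t)\in L^2_x$ is obtained from $q$ by Riesz transforms in the
Eulerian variable. The pressure gradient is thus an average of null forms,
in the following sense.

\begin{lem}\label{lem:point}
Let $\kappa(x)=|x|^{1-n}(1+|x|)^{-2}$, which is in $L^1(\R^n)$. For
$|b|\le1$ we have, pointwise at each time,
\[
|\p^bZ|\ls\sum_{|a_1|\le1}\ \sum_{|a_2|\le1+|b|}
\kappa*|\la d\p^{a_1}u,d\p^{a_2}u\ra| .
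\]
\end{lem}

\begin{proof}
Use $|\xi|^{-2}=|\xi|^{-2}(1+|\xi|^2)^{-1}+(1+|\xi|^2)^{-1}$ in
\eqref{eq:p}. In the Eulerian variable this gives $Z=K_1*q+K_2*\rho$,
where, up to constants, the components of $\hat K_1$ and $\hat K_2$ are
\[
\frac{\xi_i\xi_j\xi_k}{|\xi|^2(1+|\xi|^2)}\qquad\text{and}\qquad
\frac{\xi_k}{1+|\xi|^2}.
\]
The dyadic pieces of both kernels are bounded by a constant times
$\lambda^n\min(\lambda,\lambda^{-1})(1+\lambda|x|)^{-n-2}$. Summing in
$\lambda$ gives $|K_1|+|K_2|\ls\kappa$. Since $X(t)$ is bi-Lipschitz and
preserves measure, in the Lagrangian variable we obtain
\[
|Z|\ls\kappa*(|q|+|\rho|),\qquad
|\nabla Z|\ls\kappa*(|\nabla q|+|\nabla\rho|).
\]
The claim follows because $A$ and $\nabla A$ are bounded.
\end{proof}

The next lemma exchanges partners in a product of two null forms.

\begin{lem}\label{lem:swap}
For all $U,U',V,W\in\C^{1+n}$,
\begin{equation}\label{eq:swap}
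|\la U,U'\ra|\,|V\wedge W|\ls\cN(U,V)\cN(U',W)+\cN(U,W)\cN(U',V).
\end{equation}
\end{lem}

\begin{proof}
Let
$\Omega_{\alpha\beta}=m^{\alpha'\beta'}(U\wedge V)_{\alpha\alpha'}(U'\wedge W)_{\beta\beta'}$.
Expanding the product, we find
\begin{align*}
\Omega-\Omega^T={}&\la U,U'\ra\,V\wedge W+\la V,W\ra\,U\wedge U'\\
&-\la U',V\ra\,U\wedge W-\la U,W\ra\,V\wedge U' .
\end{align*}
The left hand side and the last two terms are bounded by the right hand
side of \eqref{eq:swap}. Now add the same identity with $U$ and $U'$
interchanged. The terms containing $U\wedge U'$ cancel, and
$2\la U,U'\ra V\wedge W$ remains.
\end{proof}

\section{Function spaces}\label{sect:fs}

Let $I$ be a compact interval. All norms in this section are taken on
$I\times\R^n$. Let $\mathcal H$ be the set of measurable functions
$h:\R\to[0,1]$ with $\int h^2\le1$. For $\C^{1+n}$-valued functions we
define the energy in frames
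\[
\|V\|_E=\|V\|_{L^\infty_tL^2_x}
+\sup_{\om\in\Sp^{n-1}}\ \sup_{h\in\mathcal H}\|h(t_\om)V^\om\|_{L^2}.
\]
The substitute for $L^2_tL^\infty_x$ is defined by the property for which
it will be used:
\[
\|U\|_S=\sup_{\|V\|_E\le1}\|\cN(U,V)\|_{L^2}.
\]
For $\C^n$-valued forcing terms we set
\[
\|f\|_N=\sup_{\|W\|_E\le1}\ \sum_{i,j}\|f_iW_j-f_jW_i\|_{L^1}.
\]
These three norms obey Minkowski's integral inequality and are invariant
under spatial translations. Hence spatial convolution with an $L^1$ kernel
is bounded in each of them. In particular, $\p^aP_\lambda$ has norm
$\ls\lambda^{|a|}$, and
$\|P_\lambda\phi\|\ls\lambda^{-k}\sum_{|a|=k}\|\p^a\phi\|$ for $k\le3$.
Multiplication by a scalar function of modulus at most one does not
increase any of the norms.

\begin{lem}\label{lem:basic}
{\rm i)} For all $\om\in\Sp^{n-1}$,
\[
\|U\|_S\ls\|U\|_{L^2_tL^\infty_x},\qquad
\|\varphi\,\ell_\om\|_S\ls\|\varphi\|_{L^2_{t_\om}L^\infty_{x_\om}}
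+\|\varphi\|_{L^\infty}.
\]

{\rm ii)} We have $\|Le^{\ii t|\nabla|}\phi\|_E\ls\|\phi\|_{L^2_x}$. If
$\hat\phi$ is supported in $|\xi|\le4\lambda$, then also
$\|Le^{\ii t|\nabla|}\phi\|_S\ls c_\lambda\|\phi\|_{L^2_x}$.

{\rm iii)} If $I$ is divided into finitely many intervals $I_k$, then
\[
\|U\|_{S(I)}^2\le\sum_k\|U\|_{S(I_k)}^2,\qquad
\sum_k\|f\|_{N(I_k)}^2\ls\|f\|_{N(I)}^2 .
\]
\end{lem}

The last bound is the analogue of the fungibility estimates in \cite{StT}
and \cite[Lemma 4.2]{BH}.

\begin{proof}
i) The first bound is H\"older's inequality. For the second, normalize the
right hand side to one. Then $|\varphi|\le h(t_\om)$ for some
$h\in\mathcal H$, and we apply \eqref{eq:null}.

ii) This follows from \eqref{eq:flux}, Theorem \ref{thm:pw} and part i).

iii) The first bound holds because restriction to $I_k$ does not increase
the $E$ norm. For the second, let $\|W^{(k)}\|_{E(I_k)}\le1$, and let
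$r_k\ge0$ satisfy $\sum r_k^2=1$. Then $W=\sum_kr_k1_{I_k}W^{(k)}$ has
$\|W\|_{E(I)}\ls1$. Hence $\sum_kr_k\|f\|_{N(I_k)}\ls\|f\|_{N(I)}$.
\end{proof}

We can now solve the linear equation in these spaces.

\begin{pro}\label{pro:lin}
Let $f,g\in L^1_tL^2_x$, and let $\psi\in C(I;L^2_x)$ solve
\[
(\p_t-\ii|\nabla|)\psi=\PP f+g .
\]

{\rm i)} For all $s,t\in I$,
\[
\|e^{-\ii t|\nabla|}\psi(t)-e^{-\ii s|\nabla|}\psi(s)\|_{L^2_x}
\ls\|f\|_N+\|g\|_{L^1_tL^2_x}.
\]

{\rm ii)} If $\psi,f,g$ have spatial Fourier support in
$\lambda/2\le|\xi|\le2\lambda$, then
\[
\|L\psi\|_S\ls c_\lambda\Big(\min_{t\in I}\|\psi(t)\|_{L^2_x}
+\|f\|_N+\|g\|_{L^1_tL^2_x}\Big).
\]
\end{pro}

\begin{proof}
The symbol of $\PP$ is $\Id-\eta\otimes\eta$. Therefore
\begin{equation}\label{eq:leray}
(\PP f)_i=\sum_jL_j(L\cdot H^{ij}),\qquad H^{ij}=f_i\be_j-f_j\be_i .
\end{equation}
By the definition of $N$,
\begin{equation}\label{eq:HW}
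\|H^{ij}\cdot W\|_{L^1}\le\|f\|_N\|W\|_E .
\end{equation}

i) The contribution of $g$ is clear. For $\phi\in L^2_x$, formula
\eqref{eq:leray} gives
\[
\int(\PP f)_i\,\overline{e^{\ii t|\nabla|}\phi}\,dx
=\sum_j\int H^{ij}\cdot\overline{Le^{\ii t|\nabla|}L_j\phi}\,dx .
\]
We integrate in time and use \eqref{eq:HW} and Lemma \ref{lem:basic} ii).
The claim follows by duality.

ii) We use Duhamel's formula from $t_0=\min I$. The free part is
controlled by part i) and Lemma \ref{lem:basic} ii). The contribution of
$g$ is an integral over $s$ of free waves multiplied by $1_{\{t>s\}}$, so
it is controlled by the same lemma. For the contribution of $f$, define
\[
\cT H=L\int_{t_0}^te^{\ii(t-s)|\nabla|}\tilde P_\lambda(L\cdot H)(s)\,ds .
\]
The kernel of $\tilde P_\lambda L_j$ is uniformly bounded in $L^1$. By
\eqref{eq:leray}, it therefore suffices to show that
$\|\cT H^{ij}\|_S\ls c_\lambda\|f\|_N$.

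Fix $V$ with $\|V\|_E\le1$ and a scalar function $\zeta$ with
$\|\zeta\|_{L^2}\le1$. Let $Q$ be $\la\cdot,\cdot\ra$ or a component of
the wedge product, and set
\[
\Lambda(H)=\iint\zeta\,Q(\cT H,V)\,dx\,dt .
\]
The supremum of $|\Lambda(H)|$ over these choices is comparable to
$\|\cT H\|_S$. As in the case of $g$, we have
$|\Lambda(H)|\ls c_\lambda\|H\|_{L^1_tL^2_x}$. Thus
\[
\Lambda(H)=\iint H\cdot W\,dx\,dt\qquad\text{with}\qquad
\|W\|_{L^\infty_tL^2_x}\ls c_\lambda .
\]
Next we test with $H=h(t_\om)\zeta'\,(\be_k-\om_k\be_0)$, where
$h\in\mathcal H$ and $\|\zeta'\|_{L^2}\le1$. Then
\[
H\cdot W=h(t_\om)\zeta'\,W^\om_k,\qquad
L\cdot H=(L_k-\om_k)\big(h(t_\om)\zeta'\big).
\]
By Cauchy-Schwarz, the function $h(t_\om)\zeta'$, extended by zero outside
$I$, satisfies the hypotheses of Theorem \ref{thm:energy} ii). By Lemma
\ref{lem:basic}, each term on the right of \eqref{eq:duh} has $S$ norm
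$\ls c_\lambda$. It follows that $\|h(t_\om)W^\om_k\|_{L^2}\ls c_\lambda$,
and hence $\|W\|_E\ls c_\lambda$. Now \eqref{eq:HW} gives
$|\Lambda(H^{ij})|\ls c_\lambda\|f\|_N$.
\end{proof}

For a solution of \eqref{eq:el} on $I=[0,T]$ we define
\begin{align*}
\cE&=\|du\|_{L^\infty_tH^3}+\sqrt\nu\,\|\nabla\p_tu\|_{L^2_tH^3}
+\sum_{1\le|a|\le3}\|d\p^au\|_E,\\
\cS&=\sup_\lambda c_\lambda^{-1}(1+\lambda)^3\|P_\lambda du\|_S,\qquad
\delta=\delta(T)=\cE+\cS .
\end{align*}
The $E$ norm of $du$ itself is left out on purpose. At that level the
dissipation would not control the error which the viscosity produces in
the weighted energy identity.

\section{Bilinear and trilinear estimates}\label{sect:bil}

In this section $u$ is a solution on $[0,T]$ with $\delta$ sufficiently
small. The definitions of $\cE$ and $\cS$ imply
\begin{equation}\label{eq:dyad}
\|P_\lambda du\|_S\ls\min(\lambda^{\frac12},\lambda^{-\frac32})\delta,\qquad
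\|P_\lambda du\|_E\ls\min(\lambda^{-1},\lambda^{-3})\delta .
\end{equation}
Summing the first bound, we get
\begin{equation}\label{eq:low}
\|d\p^au\|_S\ls\delta,\qquad |a|\le1 .
\end{equation}
For $|a|=|b|=2$, the two bounds together give
\begin{equation}\label{eq:mid}
\sum_{\mu\le\lambda}\|P_\mu d\p^au\|_S\|P_\lambda d\p^bu\|_E
\ls\delta^2\sum_{\mu\le\lambda}\mu^{\frac12}\min(\lambda,\lambda^{-1})
\ls\delta^2 ,
\end{equation}
where the sums run over both $\mu$ and $\lambda$.

\begin{pro}\label{pro:bil}
If $|a|\le|b|$, $1\le|b|\le3$ and $|a|+|b|\le4$, then
\[
\|\cN(d\p^au,d\p^bu)\|_{L^2}\ls\delta^2 .
\]
\end{pro}

\begin{proof}
If $|a|\le1$, we use \eqref{eq:low} and the definition of $S$. Otherwise
$|a|=|b|=2$. In that case we decompose both factors dyadically, place the
lower frequency in $S$ and the higher one in $E$, and use \eqref{eq:mid}.
\end{proof}

As a consequence, the pressure gradient and the divergences of the
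derivatives of $u$ are square integrable in time.

\begin{lem}\label{lem:L2}
We have
\begin{align}
\|Z\|_{L^2_tH^3}+\|\nabla p\|_{L^2_tH^3}&\ls\delta^2,\label{eq:Z}\\
\|D_i\p^\gamma u^i\|_{L^2}+\|D_i\p_t\p^\gamma u^i\|_{L^2}&\ls\delta^2,
\qquad1\le|\gamma|\le3,\label{eq:Ddiv}\\
\|\p_\alpha\Div u\|_{L^2_tH^2}&\ls\delta^2 .\label{eq:div}
\end{align}
\end{lem}

\begin{proof}
By \eqref{eq:p} and the equivalence of Eulerian and Lagrangian norms,
\[
\|Z\|_{L^2_tH^3}\ls\|\nabla q\|_{L^2}+\|\rho\|_{L^2_tH^2}.
\]
Multiplication by $A$ is bounded on $H^2$. By Leibniz' rule and
Proposition \ref{pro:bil}, the right hand side is therefore
$\ls\delta^2$. The bound for $\nabla p$ follows from \eqref{eq:f}.

For the other two bounds, note that
\[
Q_{jk}(\p_t\phi,\phi')=Q_{0k}(\p_j\phi,\phi')-Q_{0j}(\p_k\phi,\phi').
\]
Let $\Gamma_1,\Gamma_2$ be space-time derivatives of order at most $3$
each, of total order between $1$ and $4$, and with at most one $\p_t$
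between them. The last identity and Proposition \ref{pro:bil} give
\begin{equation}\label{eq:minor}
\|Q_{jk}(\Gamma_1u,\Gamma_2u)\|_{L^2}\ls\delta^2 .
\end{equation}

Now apply $\Gamma=\p^\gamma$ or $\Gamma=\p_t\p^\gamma$ to the identity
$\det(\nabla X^1,\dots,\nabla X^n)=1$. The terms in which all derivatives
fall on a single row add up to $D_i\Gamma u^i$. In every other term at
least two rows are differentiated. If $n=2$, such a term is of the form
\eqref{eq:minor}. If $n=3$, we expand it along a row which receives the
fewest derivatives. That row receives at most one derivative, so it is
bounded, and its cofactors are of the form \eqref{eq:minor}. This proves
\eqref{eq:Ddiv}.

Finally, $\det(\Id+\nabla u)=1$ says that $-\Div u$ is the sum of the
principal minors of $\nabla u$ of order at least two. We apply
$\p_\alpha\p^b$ with $|b|\le2$ and expand the minors of order three in the
same way. Then \eqref{eq:div} follows from \eqref{eq:minor}.
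\end{proof}

The following estimate is trilinear in $u$. It will be used both in the
energy identity and in Duhamel's formula.

\begin{lem}\label{lem:tri}
If $|a|+|b|\le3$, then for all $W$
\[
\iint|\p^bZ|\,|d\p^au\wedge W|\,dx\,dt\ls\delta^3\|W\|_E .
\]
In particular, $f=Z_k\nabla u^k$ satisfies
\begin{equation}\label{eq:fN}
\|\p^\gamma f\|_N\ls\delta^3,\qquad|\gamma|\le3 .
\end{equation}
\end{lem}

\begin{proof}
If $|a|\le1$, we use Cauchy-Schwarz, \eqref{eq:Z} and \eqref{eq:low}.

Let $|a|\ge2$, so that $|b|\le1$, and put $V=d\p^au$. By Lemma
\ref{lem:point} and $\kappa\in L^1$, it suffices to bound
\[
J=\iint|\la U,U'\ra|\,|V\wedge W|\,dx\,dt
\]
uniformly in $y\in\R^n$, where
\[
U=(d\p^{a_1}u)(t,x-y),\qquad U'=(d\p^{a_2}u)(t,x-y),
\]
$|a_1|\le1$ and $|a_2|\le1+|b|$. By \eqref{eq:low} and translation
invariance, $\|U\|_S\ls\delta$. Cauchy-Schwarz, with and without Lemma
\ref{lem:swap}, gives the two bounds
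\begin{align}
J&\ls\|U\|_S\|U'\|_S\|V\|_E\|W\|_E,\label{eq:J1}\\
J&\ls\|U\|_S\|U'\|_E\|V\|_S\|W\|_E,\label{eq:J2}
\end{align}
which are valid for arbitrary $U,U',V,W$.

If $|a_2|\le1$, the claim follows from \eqref{eq:J1} and \eqref{eq:low}.
Otherwise $|a_2|=2$, which forces $|b|=1$ and $|a|=2$. We then decompose
$U'$ and $V$ dyadically. We use \eqref{eq:J1} when $U'$ has the lower
frequency and \eqref{eq:J2} otherwise, and we sum by \eqref{eq:mid}.

The bound \eqref{eq:fN} follows by Leibniz' rule.
\end{proof}

\section{The elastic nonlinearity}\label{sect:nl}

Theorem \ref{thm:main} will follow from the next a priori bound.

\begin{thm}\label{thm:ap}
There is $\delta_0\in(0,1)$ such that, for all $\nu\in[0,1]$ and $T>0$,
every solution on $[0,T]$ with admissible data and $\delta\le\delta_0$
satisfies
\[
\delta\ls\eps_1:=\eps+\delta^{\frac32}.
\]
\end{thm}

We treat the two parts of $\delta$ separately, under the hypotheses of
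Theorem \ref{thm:ap}.

\begin{lem}\label{lem:E}
We have $\cE+\|G\|_{L^2_tH^3}\ls\eps_1$.
\end{lem}

\begin{lem}\label{lem:S}
We have $\cS\ls\eps_1$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:E}]
Let $z=\p^\gamma u$ with $|\gamma|\le3$. We use the weights
\[
w(t,x)=\int_{-\infty}^{t_\om}h(\tau)^2\,d\tau,\qquad h\in\mathcal H,
\]
and also the weight $w=1$, for which we set $h=0$. In both cases
$0\le w\le1$ and $dw=h(t_\om)^2\ell_\om$. For $0\le T'\le T$ we have the
identity
\begin{equation}\label{eq:id}
\begin{split}
\frac12\int w|dz|^2dx\,\Big|_{t=0}^{t=T'}
={}&\frac12\int_0^{T'}\!\!\int h(t_\om)^2|(dz)^\om|^2\,dx\,dt\\
&+\int_0^{T'}\!\!\int w\,\p_tz\cdot\Box z\,dx\,dt .
\end{split}
\end{equation}
It is justified by mollification in $x$, because $dz\in C_tL^2_x$, the
functions $\p^\gamma Z$ and $\p^\gamma G$ are in $L^2$, and
$\sqrt\nu\,\p_tz\in L^2_tH^1$. We insert \eqref{eq:wave} into the last
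integral.

\emph{Step 1: The pressure.} We claim that for $1\le|\gamma|\le3$
\begin{equation}\label{eq:press}
\int_0^T\Big|\int w\,\p_tz^i\,\p^\gamma Z_i\,dx\Big|\,dt\ls\delta^3 .
\end{equation}
Apply $\p^\gamma$ to $\p_jp=Z_k\p_jX^k$ and multiply by $A^j_i$. The
result is
\begin{equation}\label{eq:comm}
\p^\gamma Z_i=D_i\p^\gamma p
-\sum_{0\ne a\le\gamma}\binom\gamma a\,(D_i\p^au^k)\,\p^{\gamma-a}Z_k .
\end{equation}
In the contribution of the first term we integrate by parts:
\[
\int w\,\p_tz^iD_i\p^\gamma p\,dx
=-\int\big(wD_i\p_tz^i+h(t_\om)^2A^j_i\om_j\p_tz^i\big)\p^\gamma p\,dx .
\]
Since $\om_j\p_tz^i=\p_jz^i-(dz^i)^\om_j$, we have
\[
A^j_i\om_j\p_tz^i=D_iz^i-A^j_i(dz^i)^\om_j .
\]
By \eqref{eq:Ddiv} and the definition of $\cE$, the bracket is $O(\delta)$
in $L^2$. By \eqref{eq:Z}, $\p^\gamma p$ is $O(\delta^2)$ in $L^2$. This
contribution is therefore $O(\delta^3)$.

For the sum in \eqref{eq:comm} we write
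\[
\p_tz^i\,D_i\p^au^k=A^j_iQ_{0j}(z^i,\p^au^k)+(D_iz^i)\,\p_t\p^au^k .
\]
The first term contributes $O(\delta^4)$, by Lemma \ref{lem:tri} with
$W=dz^i$. One of $|a|$ and $|\gamma-a|$ is at most one, so the
contribution of the second term is bounded by a constant times
\[
\|D_iz^i\|_{L^2}\|du\|_{L^\infty_tH^3}\|Z\|_{L^2_tH^3}\ls\delta^5 .
\]
This proves \eqref{eq:press}. If $\gamma=0$ and $w=1$, the inner integral
in \eqref{eq:press} vanishes by \eqref{eq:constr}.

\emph{Step 2: The energy.} Take $w=1$. Since
$\|G-\sqrt\nu\,\nabla\p_tu\|_{L^2_tH^3}\ls\delta^2$, the viscous term in
\eqref{eq:id} equals
\[
-\sqrt\nu\int_0^{T'}\!\!\int\p_j\p_tz\cdot\p^\gamma G^j\,dx\,dt
=-\nu\int_0^{T'}\!\!\int|\nabla\p_tz|^2\,dx\,dt+O(\delta^3).
\]
Summing over $|\gamma|\le3$, we obtain
\begin{equation}\label{eq:en}
\|du\|_{L^\infty_tH^3}+\sqrt\nu\,\|\nabla\p_tu\|_{L^2_tH^3}
+\|G\|_{L^2_tH^3}\ls\eps_1 .
\end{equation}

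\emph{Step 3: The frames.} Let $1\le|\gamma|\le3$ and $h\in\mathcal H$.
The left hand side of \eqref{eq:id} is $O(\eps_1^2)$ by \eqref{eq:en}.
After an integration by parts, the viscous term is bounded by a constant
times
\[
\sqrt\nu\,\big(\|\nabla\p_tz\|_{L^2}+\|\p_tz\|_{L^2}\big)
\|\p^\gamma G\|_{L^2}\ls\eps_1^2 .
\]
Here we used \eqref{eq:en} and $|\gamma|\ge1$. Together with
\eqref{eq:press}, this gives $\|h(t_\om)(dz)^\om\|_{L^2}\ls\eps_1$,
uniformly in $h$ and $\om$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:S}]
Put $\eps_{1,\lambda}=(1+\lambda)^{-3}\eps_1$. We have to show that
$\|P_\lambda du\|_S\ls c_\lambda\eps_{1,\lambda}$.

\emph{Step 1: The gradient part.} By Lemma \ref{lem:basic} i), it suffices
to prove
\begin{equation}\label{eq:grad}
\|P_\lambda\PP^\perp du\|_{L^2_tL^\infty_x}
\ls\min(\lambda^{\frac12},\lambda^{-\frac32})\delta^2 .
\end{equation}
By Bernstein's inequality and \eqref{eq:div}, the left hand side is
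$\ls\lambda^{\frac n2-1}(1+\lambda)^{-2}\delta^2$. This is sufficient
unless $n=2$ and $\lambda<1$. In that case we use \eqref{eq:B}, with
$B^j_\alpha=Q_{\alpha i}(u^i,u^j)$. We decompose both factors dyadically.
Bernstein's inequality and \eqref{eq:dyad} then give the bound
\[
\lambda\sum_{\mu'\ge\lambda/8}\ \sum_{\mu\le\mu'}
\|P_\mu du\|_S\|P_{\mu'}du\|_E
\ls\lambda\delta^2\sum_{\mu'\ge\lambda/8}(\mu')^{-\frac12}
\ls\lambda^{\frac12}\delta^2 .
\]

\emph{Step 2: Dissipation of the full gradient.} Let
$T_\lambda=(\nu\lambda^2)^{-1}$, with $T_\lambda=\infty$ if $\nu=0$. For
$\nu>0$ we claim that
\begin{equation}\label{eq:diss}
\|P_\lambda du\|_{L^2}\ls(1+T_\lambda^{\frac12})\,\eps_{1,\lambda}.
\end{equation}
Let $z=P_\lambda u$. Integrating $z\cdot\Box z$ over $[0,T]\times\R^n$, we
find
\[
\|\nabla z\|_{L^2}^2\ls\|\p_tz\|_{L^2}^2
+\lambda^{-1}\|dz\|_{L^\infty_tL^2_x}^2
+\lambda^{-1}\|\Box z\|_{L^2}\|\nabla z\|_{L^2}.
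\]
By Lemma \ref{lem:E}, \eqref{eq:wave} and \eqref{eq:Z},
\[
\|\p_tz\|_{L^2}\ls T_\lambda^{\frac12}\eps_{1,\lambda},\quad
\|dz\|_{L^\infty_tL^2_x}\ls\eps_{1,\lambda},\quad
\|\Box z\|_{L^2}\ls(1+\lambda)\eps_{1,\lambda}.
\]
Since $\nu\le1$, we have $\lambda^{-1}\le T_\lambda^{1/2}$, and
\eqref{eq:diss} follows.

\emph{Step 3: The divergence free part.} By \eqref{eq:half}, it remains to
prove $\|LP_\lambda\psi\|_S\ls c_\lambda\eps_{1,\lambda}$. Let
$I'\subset[0,T]$ be an interval of length at most $T_\lambda$. By
Cauchy-Schwarz in time,
\[
\sqrt\nu\,\|P_\lambda\p_jG^j\|_{L^1(I';L^2_x)}
\ls\|P_\lambda G\|_{L^2(I'\times\R^n)} .
\]
Hence Proposition \ref{pro:lin} ii) gives
\begin{equation}\label{eq:short}
\|LP_\lambda\psi\|_{S(I')}\ls c_\lambda\Big(
\min_{I'}\|P_\lambda\psi\|_{L^2_x}+\|P_\lambda f\|_{N(I')}
+\|P_\lambda G\|_{L^2(I'\times\R^n)}\Big).
\end{equation}
On the whole interval $[0,T]$, Lemma \ref{lem:E} and \eqref{eq:fN} give
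\begin{equation}\label{eq:whole}
\|P_\lambda\psi\|_{L^\infty_tL^2_x}+\|P_\lambda f\|_N+\|P_\lambda G\|_{L^2}
\ls\eps_{1,\lambda}.
\end{equation}

\underline{Case 1: $T\le T_\lambda$.} We take $I'=[0,T]$ in
\eqref{eq:short}. This covers the inviscid problem.

\underline{Case 2: $1\le T_\lambda<T$.} Divide $[0,T]$ into intervals
$I_k$ with lengths between $T_\lambda/2$ and $T_\lambda$. By
\eqref{eq:diss},
\[
\sum_k\min_{I_k}\|P_\lambda\psi\|_{L^2_x}^2
\ls T_\lambda^{-1}\|P_\lambda du\|_{L^2}^2\ls\eps_{1,\lambda}^2 .
\]
We square \eqref{eq:short} with $I'=I_k$ and sum over $k$. The claim
follows from Lemma \ref{lem:basic} iii) and \eqref{eq:whole}.

\underline{Case 3: $T_\lambda<1$.} Lemma \ref{lem:basic} i), Bernstein's
inequality and \eqref{eq:diss} give
\[
\|LP_\lambda\psi\|_S\ls\lambda^{\frac n2}\|P_\lambda du\|_{L^2}
\ls c_\lambda\eps_{1,\lambda}.\qedhere
\]
\end{proof}

The two lemmas prove Theorem \ref{thm:ap}, and we can conclude.

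\begin{proof}[Proof of Theorem \ref{thm:main}]
i) Consider the maximal solution on $[0,T^*)$. On any compact subinterval
$I'$, Lemma \ref{lem:basic} i) and Bernstein's inequality give
\[
c_\lambda^{-1}(1+\lambda)^3\|P_\lambda du\|_{S(I')}
\ls|I'|^{\frac12}\|du\|_{L^\infty(I';H^3)} .
\]
The same bound holds trivially for
$\|h(t_\om)(d\p^au)^\om\|_{L^2(I'\times\R^n)}$ with $|a|\le3$. Hence
$\delta(T)$ is finite and continuous on $(0,T^*)$, and
$\lim_{T\to0}\delta(T)\ls\eps$. If $\eps_0$ is small, Theorem
\ref{thm:ap} and a continuity argument give $\delta(T)\ls\eps$ for all
$T<T^*$. None of the constants depends on $\nu$. Returning to Eulerian
variables, we obtain \eqref{eq:main} on $[0,T^*)$, and therefore
$T^*=\infty$.

ii) Let $\nu=0$. By time reversal it suffices to consider $t\to+\infty$.
We apply Proposition \ref{pro:lin} i) to the derivatives of
\eqref{eq:half}, and use Lemma \ref{lem:basic} iii) and \eqref{eq:fN}. For
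any finite increasing sequence $(t_k)$ in $[0,\infty)$, this gives
\[
\sum_k\|e^{-\ii t_{k+1}|\nabla|}\psi(t_{k+1})
-e^{-\ii t_k|\nabla|}\psi(t_k)\|_{H^3}^2\ls\eps^6 .
\]
Thus $e^{-\ii t|\nabla|}\psi(t)$ converges in $H^3$ to a divergence free
limit $\psi_+$. Let $u_+$ be a free wave with
$du_+=\re Le^{\ii t|\nabla|}\psi_+$. Then
$\|\PP du(t)-du_+(t)\|_{H^3}\to0$.

By density and the dispersive estimate, $du_+(t)\to0$ in $L^\infty_x$.
Hence $\PP du(t)\to0$ in $L^\infty_x$ as well. The function $B_\alpha$ in
\eqref{eq:B} is a polynomial in $du$ without constant or linear terms, so
the tame product estimate gives
\[
\|\PP^\perp du\|_{H^3}\ls\|du\|_{H^3}\|du\|_{L^\infty_x}
\ls\eps\|\PP du\|_{L^\infty_x}+\eps\|\PP^\perp du\|_{H^3}.
\]
We absorb the last term and conclude that
$\|\PP^\perp du(t)\|_{H^3}\to0$. This completes the proof.
\end{proof}

\end{document}
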